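# Automatic continuity, small index and the Bergman property from stationary independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a countable structure with a stationary weak independence relation. We prove that $\operatorname{Aut}(M)$ has the small index property, automatic continuity, the Bergman property and a universal sequence of words. This settles these questions for the generic tournament and for ordered structures such as the ordered random graph. The first three properties follow for all countable homogeneous oriented graphs. All of this comes from one interpolation theorem, which writes arbitrary continuous maps into $\operatorname{Aut}(M)$ as products of eight homomorphisms.

## 1. Introduction

Let $M$ be a countable structure, and give $G=\operatorname{Aut}(M)$ the topology of pointwise convergence. We study four properties of $G$.

* **Small index property:** every subgroup of index less than $2^{\aleph_0}$ is open.
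* **Automatic continuity:** every homomorphism into a separable topological group is continuous.
* **Strong boundedness:** whenever subsets $W_0\subseteq W_1\subseteq\cdots$ exhaust $G$, we have $G=W_m^k$ for some $m,k$. This implies uncountable cofinality and both the group and the semigroup Bergman property.
* **A universal sequence:** there are words $w_n$ in finitely many letters such that every sequence $(g_n)$ in $G$ equals $(w_n(\bar x))$ for some tuple $\bar x$ in $G$.

Dolinka [5], building on an idea of Péresse, proved the Bergman property for the endomorphism monoids of many Fraïssé limits with amalgamated free sums. His argument uses non-invertible maps and does not apply to automorphism groups.

### Previous results

For groups there have been two general methods.

The first uses automorphisms of small support. It gives all four properties for the symmetric group and for $\operatorname{Aut}(\mathbb Q,<)$; see [1, 4, 6, 10, 19, 22].

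The second uses ample generics [8, 12]. It gives the first three properties for the random graph and for other $\omega$-categorical free amalgamation structures [20]. Ample generics fail for many ordered structures [13], and their existence for the generic tournament is a long-standing question.

Kwiatkowska and Panagiotopoulos [14, §1] single out the random poset and the generic tournament as the classical structures for which none of the first three properties was known; see also [17, Question 5.2.7]. The random poset is treated in a recent preprint of Lupini [16], which I know through [23]. Hyde, Jonušas, Mitchell and Péresse [10, Question 1.9] ask whether the automorphism group of the random graph has a universal sequence.

### New results

Our hypothesis is that $M$ has an *independence relation* in the sense of Definition 2.1. This includes the stationary independence relations of Tent and Ziegler [21], Li's non-symmetric stationary weak independence relations (SWIRs) [15], and the local versions of both. The relation is *global* if it is defined over the empty set.

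**Theorem A.** *Let $M$ be a countable structure with an independence relation, and let $G=\operatorname{Aut}(M)$.*

1. *If $W=W^{-1}$ and fewer than $2^{\aleph_0}$ left translates of $W$ cover $G$, then $W^{16}$ is a neighbourhood of $1$. Hence $G$ has the small index property and automatic continuity.*
2. *If $M$ is $\omega$-categorical or the relation is global, then $G$ is strongly bounded.*
3. *If the relation is global, then $G$ has a universal sequence of group words in $16$ letters.*

**Corollary B.** *All four properties hold for the automorphism groups of the generic tournament, the random graph, the random poset, the ordered random graph, the ordered Henson graphs, and the generic structure with $n$ linear orders. The first three hold for every countable homogeneous oriented graph.*

To my knowledge, all four properties are new for the tournament, for the ordered graphs and for $n\ge2$ orders. The fourth is new for the random graph, where it answers the question from [10]. We do not decide whether every structure homogeneous in a finite relational language has the small index property.

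Theorem A is deduced from the following result. Write $G_A$ for the pointwise stabilizer of $A$.

**Theorem C (interpolation).** *Let $M$ and $G$ be as in Theorem A. Let $L$ be a group with normal subgroups $L_0\ge L_1\ge\cdots$ having trivial intersection, such that each $L/L_n$ is countable and left-orderable. Take the $L_n$ as basic neighbourhoods of the identity $e$. Let $P\subseteq L$ be compact with $e\in P$.*

*There is a finite set $A_P\subseteq M$, empty if the relation is global, with the following property. For every continuous map $F:P\to G_{A_P}$ with $F(e)=1$, there are homomorphisms $\varphi_1,\dots,\varphi_8:\langle P\rangle\to G$ such that*
$$F(\lambda)=\varphi_1(\lambda)^{-1}\varphi_2(\lambda)\,\varphi_3(\lambda)^{-1}\varphi_4(\lambda)\cdots\varphi_7(\lambda)^{-1}\varphi_8(\lambda)\qquad(\lambda\in P).$$

The proof has three steps. Two actions can be perturbed so that their quotient sends a given tuple to prescribed independent positions (Lemma 3.2). Two such quotients can be made to meet in the middle (Lemma 2.3 and Proposition 4.1). Baire category then turns approximate solutions into exact ones, a step modelled on the simplicity proofs in [21].

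## 2. Independence relations

We give $M$ the relational language with one symbol for each $G$-orbit of tuples. This does not change $G$, and now every isomorphism between finite substructures extends to an automorphism.

We write $AB$ for $A\cup B$. Tuples are finite, and we also use a tuple to denote its set of entries. We write $b\equiv_A b'$ if $b$ and $b'$ lie in the same $G_A$-orbit.

**Definition 2.1.** An *independence relation* on $M$ consists of the following data. First, there is a $G$-invariant family of finite sets, called *bases*, such that every finite set lies in a base. Second, there is a $G$-invariant relation $B\perp_A C$, for $A$ a base and $B,C$ finite, satisfying:

* **(Mon)** If $B\perp_AC$, $B'\subseteq AB$ and $C'\subseteq AC$, then $B'\perp_AC'$.
* **(Base)** If $B\perp_AC$ and $A'\supseteq A$ is a base contained in $AB$ or in $AC$, then $B\perp_{A'}C$.
* **(Ex)** For all $A,B,C$ there is $g\in G_A$ with $gB\perp_AC$.
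* **(Sta)** If $b\equiv_Ab'$, $b\perp_AC$ and $b'\perp_AC$, then $b\equiv_{AC}b'$.
* **(Un)** If $B,C\supseteq A$ are bases and $B\perp_AC$, then $BC$ is a base.

The relation is *global* if $\varnothing$ is a base.

A SWIR is the case where all finite sets are bases, and a local SWIR is the case where all nonempty finite sets are. In these cases (Un) is automatic, and our form of (Mon) follows from the usual one by (Ex) and (Sta).

By invariance, (Ex) and (Sta) also hold with the two sides exchanged. So the *opposite* relation, $C\perp_AB$, is again an independence relation.

**Lemma 2.2.** *Let $A\subseteq E$ be bases. If $E\perp_Ac$ and $B\perp_Ec$, then $B\perp_Ac$.*

*Proof.* Choose $c'\equiv_Ac$ with $BE\perp_Ac'$. By (Mon) and (Sta), $c'\equiv_Ec$. By (Base) and (Mon), $B\perp_Ec'$, so (Sta) gives $c'\equiv_{BE}c$. Now use invariance and (Mon). ∎

**Lemma 2.3.** *Suppose $E\perp_CE'$, and let $A,A'$ be bases with $C\subseteq A\subseteq E$ and $C\subseteq A'\subseteq E'$. For every finite $S$ there is $s\in G_{AA'}$ with*
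$$E\perp_A sS\qquad\text{and}\qquad sS\perp_{A'}E'.$$

*Proof.* By (Base) and (Mon), $E\perp_AE'$ and $A\perp_{A'}E'$.

Choose $s_1\in G_{A'}$ with $s_1(SA)\perp_{A'}E'$. By (Sta), we can compose $s_1$ with an element of $G_{E'}$ so that it also fixes $A$ pointwise.

Next choose $k\in G_A$ with $kE\perp_A(s_1S)E'$. By (Sta), there is $s_2\in G_{AE'}$ such that $s_2k$ fixes $E$ pointwise. Put $s=s_2s_1$. Applying $s_2$ to $kE\perp_As_1S$ and to $s_1S\perp_{A'}E'$ gives the result. ∎

The next lemma is a standard argument; compare [21].

**Lemma 2.4.** *For bases $A\subseteq B$ there is $f\in G_A$ with $G_A=G_B\,f\,G_B\,f^{-1}G_B$.*

*Proof.* Let $b$ enumerate $B$, and choose $f\in G_A$ with $b\perp_Afb$. Given $g\in G_A$, choose $b'\equiv_Ab$ with $B\cup gB\perp_Ab'$. By (Sta) on the right, $b'=ufb$ for some $u\in G_B$. By (Sta) on the left, $gb\equiv_{b'}b$. Hence
$$g\in G_{b'}G_B=ufG_Bf^{-1}u^{-1}G_B.\qquad∎$$

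## 3. Extending and perturbing actions

Let $X$ be a countable structure in the language of $M$. A *base of $X$* is a finite substructure isomorphic to a base of $M$. Call $X$ *admissible* if each of its finite subsets lies in a base.

In an admissible structure, $B\perp_AC$ is defined by embedding $ABC$ in $M$. This does not depend on the embedding. A *type* over a finite set $E\subseteq X$ is the isomorphism type over $E$ of a tuple in some extension of $E$ that embeds in $M$. There are countably many types over $E$.

Throughout this section, $\Lambda$ is a countable group with a left-invariant linear order. The first lemma is a variant of the Katětov-type constructions of Müller [18] and of Kwiatkowska, Sullivan and Winkel.

**Lemma 3.1.** *Let $\Lambda$ act by automorphisms on an admissible structure $X$. Let $E\subseteq X$ be a base and $p$ a type over $E$. The action extends to a structure $X'\supseteq X$, isomorphic to $M$, which contains a realization $y$ of $p$ such that*
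$$B\perp_{\lambda E}\lambda y\quad\text{for all }\lambda\in\Lambda\text{ and all finite }B\subseteq X\cup\bigcup_{\mu<\lambda}\mu y.\tag{1}$$

*Proof.* By lengthening the tuple and using (Mon), we may assume that $E$ together with a realization of $p$ is a base.

Let $\lambda_1<\dots<\lambda_m$, and let $X_0\subseteq X$ be a base containing every $\lambda_iE$. Embed $X_0$ in $M$. Successively choose realizations $y_{\lambda_i}$ of the translated types $\lambda_ip$ with
$$X_0\,y_{\lambda_1}\cdots y_{\lambda_{i-1}}\perp_{\lambda_iE}y_{\lambda_i}.$$
By (Sta), these conditions determine the isomorphism type of $(y_{\lambda_1},\dots,y_{\lambda_m})$ over $X_0$, including all equalities. By (Un), the set $X_0y_{\lambda_1}\cdots y_{\lambda_m}$ is a base.

By (Mon), these finite structures are compatible as $X_0$ and $\{\lambda_1,\dots,\lambda_m\}$ grow. Their direct limit is an admissible structure $X_1=X\cup\bigcup_\lambda y_\lambda$.

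For $\gamma\in\Lambda$, consider the assignment $x\mapsto\gamma x$ on $X$ together with $y_\lambda\mapsto y_{\gamma\lambda}$. It preserves the defining conditions because the order is left-invariant, so it defines an automorphism of $X_1$. This extends the action, and the tuple $y$ indexed by the identity satisfies (1).

Repeat the construction to obtain a chain $X_1\subseteq X_2\subseteq\cdots$ in which every type over every base is eventually realized. Its union $X'$ realizes every type over every finite subset. Hence $X'\cong M$ by back-and-forth. ∎

A *triple* is $z=(\alpha,c,\beta)$, where $\alpha,\beta:\Lambda\to G$ are homomorphisms and $c\in G$. Put
$$\psi_z(\lambda)=\beta(\lambda)^{-1}\,c\,\alpha(\lambda).$$
Let $Q\subseteq\Lambda$ and $K\subseteq M$ be finite. A triple $(\alpha',c',\beta')$ is *$(Q,K)$-close* to $z$ if $\alpha'(\lambda),c',\beta'(\lambda)$ agree on $K$ with $\alpha(\lambda),c,\beta(\lambda)$ respectively, for all $\lambda\in Q$. Put
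$$K^z=K\cup cK\cup\alpha(Q)K\cup\beta(Q)K.$$

**Lemma 3.2.** *Let $z,Q,K$ be as above, and write $\psi=\psi_z$. Let $A$ and $E$ be bases containing $K^z$, with $\psi(\lambda)A\subseteq E$ for all $\lambda\in Q$. Let $t$ be a tuple, and let $h_\lambda\in G$ satisfy*
$$h_\lambda|_A=\psi(\lambda)|_A,\qquad E\perp_{\psi(\lambda)A}h_\lambda t\qquad(\lambda\in Q).$$
*Then some triple $z'$ that is $(Q,K)$-close to $z$ satisfies $\psi_{z'}(\lambda)t=h_\lambda t$ for all $\lambda\in Q$.*

*Proof.* Apply Lemma 3.1 twice.

* From $\alpha$ and the type of $t$ over $A$, obtain an action $\tilde\alpha$ on $X\supseteq M$ and a tuple $x$.
* From $\beta$ and the type of the concatenation $(h_\lambda t)_{\lambda\in Q}$ over $E$, obtain an action $\tilde\beta$ on $Y\supseteq M$ and a tuple $y=(y^\lambda)_{\lambda\in Q}$.

Both $X$ and $Y$ are isomorphic to $M$. For $\lambda\in Q$ put
$$u_\lambda=\tilde\alpha(\lambda)x,\qquad v_\lambda=\tilde\beta(\lambda)y^\lambda,\qquad A_\lambda=\alpha(\lambda)A.$$
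We compare the families $(u_\lambda)$ and $(v_\lambda)$. Below, $\lambda$ and $\mu$ range over $Q$.

In $X$, property (1) gives
$$B\perp_{A_\lambda}u_\lambda\quad\text{for finite }B\subseteq M\cup\bigcup_{\mu<\lambda}u_\mu.\tag{2}$$
In $Y$ we have $E\perp_{\psi(\lambda)A}y^\lambda$. Since $\beta(\lambda)\psi(\lambda)=c\alpha(\lambda)$, applying $\tilde\beta(\lambda)$ gives $\beta(\lambda)E\perp_{cA_\lambda}v_\lambda$. Combining this with (1) by Lemma 2.2, we get
$$B\perp_{cA_\lambda}v_\lambda\quad\text{for finite }B\subseteq M\cup\bigcup_{\mu<\lambda}v_\mu.\tag{3}$$
If $a$ enumerates $A$, there are isomorphisms of tuples
$$(\alpha(\lambda)a,\,u_\lambda)\cong(a,t)\cong(\psi(\lambda)a,\,h_\lambda t)\cong(c\alpha(\lambda)a,\,v_\lambda).\tag{4}$$

Start with the restriction of $c$ to $K\cup\alpha(Q)A$, viewed as a partial isomorphism from $X$ to $Y$. Take the elements of $Q$ in increasing order. At each step, (2), (3), (4) and (Sta) show that the partial isomorphism extends by $u_\lambda\mapsto v_\lambda$. Extend the resulting finite map to an isomorphism $\theta:X\to Y$.

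Choose an isomorphism $i:M\to X$ that is the identity on $A$ and sends $t$ to $x$. Choose an isomorphism $j:M\to Y$ that is the identity on $E$ and sends each $h_\lambda t$ to $y^\lambda$. Define $z'$ by
$$\alpha'(\lambda)=i^{-1}\tilde\alpha(\lambda)\,i,\qquad c'=j^{-1}\theta\, i,\qquad\beta'(\lambda)=j^{-1}\tilde\beta(\lambda)\,j\qquad(\lambda\in\Lambda).$$
Both $i$ and $j$ are the identity on $K^z$, so $z'$ is $(Q,K)$-close to $z$. Finally, for $\lambda\in Q$,
$$\psi_{z'}(\lambda)t=j^{-1}\tilde\beta(\lambda)^{-1}\theta u_\lambda=j^{-1}y^\lambda=h_\lambda t.\qquad∎$$

## 4. Proof of Theorem C

Let $\mathcal G=C(P,G)$, with pointwise multiplication and the compact-open topology. It is a Polish group, because $P$ is compact metrizable. A basic neighbourhood of $F$ consists of all $F'$ with $F'(\lambda)|_K=F(\lambda)|_K$ for every $\lambda\in P$, where $K\subseteq M$ is finite.

By compactness, $P$ has finite image in each $L/L_n$. For the same reason, given $F$ and $K$, the restriction $F(\lambda)|_K$ depends only on $\lambda L_n$ once $n$ is large.

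Let $\mathcal H_0\subseteq\mathcal G$ consist of the restrictions to $P$ of homomorphisms $L\to G$ that are trivial on some $L_n$. Let $\mathcal H$ be its closure. A member of $\mathcal H$ respects every group relation among elements of $P$, so it extends to a homomorphism $\langle P\rangle\to G$.

Let $Z=\mathcal H\times G\times\mathcal H$, a Polish space. For $z=(\alpha,c,\beta)\in Z$ put $\psi_z=\beta^{-1}c\alpha\in\mathcal G$. Define a continuous map
$$\Phi:Z\times Z\to\mathcal G,\qquad\Phi(z,w)=\psi_w^{-1}\psi_z.$$

**Proposition 4.1.** *For nonempty open $U,V\subseteq Z$, the set $\Phi(U\times V)$ is somewhere dense in $\mathcal G$.*

*Proof.* **Preparation.** Choose $z\in U$ and $w\in V$ in $\mathcal H_0\times G\times\mathcal H_0$. Choose a finite $K$ such that the basic neighbourhoods of $z$ and $w$ determined by $K$ lie in $U$ and $V$.

The four homomorphisms take finitely many values on $P$. So the sets $K^z$ and $K^w$, defined with $P$ in place of $Q$, are finite. Let $C$ be a base containing both.

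Write $\psi=\psi_z$ and $\chi=\psi_w$. Choose bases $A,A'\supseteq C$, and then bases $E,E'$, such that
$$C\subseteq\psi(\lambda)A\subseteq E,\qquad C\subseteq\chi(\lambda)A'\subseteq E'\qquad(\lambda\in P).\tag{5}$$

By (Ex) there is $k\in G_C$ with $E\perp_CkE'$. Replace $w=(\alpha,c,\beta)$ by $(\alpha,kc,k\beta k^{-1})$, and replace $E'$ by $kE'$. This replaces $\chi$ by $k\chi$ and preserves (5). It changes neither $K^w$ nor the basic neighbourhood of $w$ determined by $K$. We may therefore assume
$$E\perp_CE'.\tag{6}$$

We show that $\Phi(U\times V)$ is dense in the nonempty open set
$$O=\{F\in\mathcal G:\ \chi(\lambda)F(\lambda)|_A=\psi(\lambda)|_A\text{ for all }\lambda\in P\}.$$

**Approximation.** Fix $F\in O$ and a tuple $t$. Let $t'$ enumerate the finite set $\bigcup_{\lambda\in P}F(\lambda)t$. Choose $n$ so that the four homomorphisms are trivial on $L_n$ and $F(\lambda)t$ depends only on $\lambda L_n$. Put $\Lambda=L/L_n$ and fix a left order on it. Identify the finite image $Q$ of $P$ in $\Lambda$ with a set of representatives in $P$.

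Let $\lambda\in Q$. By (5), (6) and Lemma 2.3, there is $s_\lambda\in G$ fixing $\psi(\lambda)A\cup\chi(\lambda)A'$ pointwise such that $h'_\lambda=s_\lambda\chi(\lambda)$ satisfies
$$E\perp_{\psi(\lambda)A}h'_\lambda t',\qquad h'_\lambda t'\perp_{\chi(\lambda)A'}E'.\tag{7}$$

Put $h_\lambda=h'_\lambda F(\lambda)$. Since $F\in O$, we have $h_\lambda|_A=\psi(\lambda)|_A$. Also $h_\lambda t\subseteq h'_\lambda t'$, so $E\perp_{\psi(\lambda)A}h_\lambda t$. Lemma 3.2 gives $z'\in U$ with
$$\psi_{z'}(\lambda)t=h_\lambda t\qquad(\lambda\in Q).$$

Likewise $h'_\lambda|_{A'}=\chi(\lambda)|_{A'}$. By the second half of (7), Lemma 3.2 for the opposite relation gives $w'\in V$ with
$$\psi_{w'}(\lambda)t'=h'_\lambda t'\qquad(\lambda\in Q).$$

Since $F(\lambda)t\subseteq t'$, we obtain
$$\Phi(z',w')(\lambda)\,t=\psi_{w'}(\lambda)^{-1}h'_\lambda F(\lambda)t=F(\lambda)t\qquad(\lambda\in Q).$$
The first and last expressions depend only on $\lambda L_n$, so they agree for all $\lambda\in P$. As $t$ was arbitrary, $F$ lies in the closure of $\Phi(U\times V)$. ∎

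Let $R$ be the image of $\Phi$. It is symmetric. It is also analytic, so it has the Baire property.

By Proposition 4.1, the preimage under $\Phi$ of a closed nowhere dense set is nowhere dense. So preimages of meagre sets are meagre. By Baire's theorem in $Z\times Z$, the set $R$ is nonmeagre in every open set that it meets.

Pettis's theorem [11, 9.9] says that $S^{-1}S$ is a neighbourhood of the identity whenever $S$ is nonmeagre and has the Baire property. Hence $RR\supseteq C(P,G_{A_P})$ for some finite $A_P$.

Suppose that the relation is global. Apply Lemma 3.2 to the trivial triple with $K=A=E=\varnothing$. Its hypotheses then hold for arbitrary $h_\lambda$, so the maps $\psi_z$ are dense in $\mathcal G$. They belong to $R$, as we may take $w$ trivial. Thus $R$ is nonmeagre in every nonempty open set, and hence comeagre. It follows that $RR=\mathcal G$, so we may take $A_P=\varnothing$.

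Finally, every $F\in RR$ has the form
$$F=(\varphi_1^{-1}c_1\varphi_2)(\varphi_3^{-1}c_2\varphi_4)(\varphi_5^{-1}c_3\varphi_6)(\varphi_7^{-1}c_4\varphi_8),\qquad\varphi_i\in\mathcal H,\ c_i\in G.$$
Move the constants to the right, replacing the $\varphi_i$ by conjugates. The resulting constant is $c_1c_2c_3c_4=F(e)=1$. This proves Theorem C. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *There is an open subgroup $H\le G$ with the following property. For every sequence $g_n\to1$ in $H$ there are maps $u_1,\dots,u_8:\{0,1\}^{\mathbb N}\to G$ such that*
$$g_n=\prod_{i=1}^8\big(u_i(\sigma)^{-1}u_i(\tau)\big)^{(-1)^i}$$
*whenever $\sigma$ and $\tau$ first differ at coordinate $n$.*

*Proof.* Let $L=\mathbb Z^{\mathbb N}$, and let $L_n$ consist of the sequences whose first $n$ coordinates vanish. Let $P=\{-1,0,1\}^{\mathbb N}$ and $H=G_{A_P}$.

Put $F(0)=1$, and put $F(\lambda)=g_n$ if $n$ is the first nonzero coordinate of $\lambda$. This map is continuous because $g_n\to1$. Apply Theorem C, evaluate at $\lambda=\tau-\sigma$, and let $u_i$ be the restriction of $\varphi_i$. ∎

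**Part 1.** Suppose that $W^{16}$ is not a neighbourhood of $1$. Choose $g_n\to1$ in $H\setminus W^{16}$ and apply Lemma 5.1.

There are fewer than $2^{\aleph_0}$ eight-tuples of the covering translates. So there are $\sigma\ne\tau$ such that, for each $i$, the elements $u_i(\sigma)$ and $u_i(\tau)$ lie in the same translate. Each of the eight factors then lies in $W^2$. Thus some $g_n$ lies in $W^{16}$, a contradiction.

Taking $W$ to be a subgroup gives the small index property. The case of countably many translates is the Steinhaus property, which implies automatic continuity [19, Proposition 2].

**Part 2.** Let $W_0\subseteq W_1\subseteq\cdots$ exhaust $G$. We claim that some $W_m^{16}$ is a neighbourhood of $1$.

If not, choose $g_n\to1$ with $g_n\in H\setminus W_n^{16}$, and apply Lemma 5.1. For some $m$, infinitely many $\sigma$ have all $u_i(\sigma)^{\pm1}$ in $W_m$. Two of these first differ at a coordinate $n\ge m$. Then $g_n\in W_m^{16}\subseteq W_n^{16}$, a contradiction.

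So $G_B\subseteq W_m^{16}$ for some $m$ and some base $B$. If $M$ is $\omega$-categorical, then $G_B$ has finitely many double cosets. If the relation is global, Lemma 2.4 gives $G=G_BfG_Bf^{-1}G_B$. In either case, increase $m$ so that $W_m$ contains $1$ and the finitely many extra elements needed. Then $G=W_m^{50}$.

**Part 3.** Choose bases $\varnothing=A_0\subseteq A_1\subseteq\cdots$ exhausting $M$. Let $f_n\in G_{A_n}$ be given by Lemma 2.4 for $A_n\subseteq A_{n+1}$. Iterating that lemma gives, for each $n$, a single word that expresses any element of $G$ in terms of $f_0,\dots,f_{n-1}$ and $3^n$ suitable elements of $G_{A_n}$.

Given an arbitrary sequence $(g_n)$, express $g_n$ using the $n$th word. Form a sequence $(k_m)$ whose $n$th block lists $f_n$ and the $3^n$ elements used for $g_n$. Then $k_m\to1$. Each $g_n$ is a word in the $k_m$, and these words do not depend on the sequence $(g_n)$.

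Now let $L=\mathbb Z[x^{\pm1}]\rtimes\langle s\rangle$, where $s$ has infinite order and acts as multiplication by $x$. Put $L_n=(x-1)^n\mathbb Z[x^{\pm1}]$. These normal subgroups have trivial intersection. Each quotient $L/L_n\cong\mathbb Z^n\rtimes\mathbb Z$ is left-orderable, being an extension of left-orderable groups.

Let $\lambda_m=(x-1)^m\in L$. Then $\lambda_m\to e$ and $\lambda_{m+1}=s\lambda_ms^{-1}\lambda_m^{-1}$. So each $\lambda_m$ is a fixed word in $s$ and $\lambda_0$.

Apply Theorem C to $P=\{e,s,\lambda_0,\lambda_1,\dots\}$, with $F(\lambda_m)=k_m$ and $F(e)=F(s)=1$. Each $k_m$, and hence each $g_n$, is then a fixed word in the sixteen elements $\varphi_i(s),\varphi_i(\lambda_0)$. ∎

Treating inverses as new letters gives a universal sequence of semigroup words in $32$ letters, which is the form asked for in [10].

**Remark 5.2.** Lemma 5.1 passes from an open subgroup to the whole group. So part 1 and the $\omega$-categorical case of part 2 also hold for $\operatorname{Aut}(N)$ whenever it has an open subgroup topologically isomorphic to a group as in Theorem A.

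## 6. Examples and proof of Corollary B

The relations in (a)–(d) are standard [2, 15, 21]. In each we require $B\cap C\subseteq A$, together with the stated condition for all $b\in B\setminus A$ and $c\in C\setminus A$. All finite sets are bases, so the relations are global.

**(a) Free amalgamation classes.** No tuple of $ABC$ in a basic relation contains both $b$ and $c$. This covers the random graph and the Henson graphs and digraphs.

**(b) The generic tournament.** There is an arc $b\to c$. The same rule works for the generic oriented graphs omitting an independent $n$-set. It also works for the generic $n$-partite tournament with named parts, applied to $b,c$ in different parts.

**(c) The order $(\mathbb Q,<)$, with or without a generic finite colouring.** If $c<b$, then $c<a<b$ for some $a\in A$.

**(d) The random poset, with or without a generic finite colouring.** If $b$ and $c$ are comparable, some $a\in A$ lies between them.

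**(e) Free superpositions of finitely many of the above.** Take the conjunction of the relations. All the prescribed amalgams have the same underlying set, namely the disjoint union over $A$. They can therefore be superposed, which gives (Ex). The other axioms hold in each language separately.

Examples (a)–(e) and Theorem A prove the first sentence of Corollary B.

**(f) Amalgamated free sums.** Suppose a Fraïssé class satisfies Dolinka's condition (†): amalgams over finitely generated structures have pushouts, and the two canonical maps into the pushout are embeddings. Declare $B\perp_AC$ when $\langle ABC\rangle$ is the pushout of $\langle AB\rangle$ and $\langle AC\rangle$ over $\langle A\rangle$.

Existence and uniqueness of pushouts give (Ex) and (Sta). For substructures $A\le B'\le B$ we have $B*_AC=B*_{B'}(B'*_AC)$, which gives (Mon) and (Base). The relation is global when sums over $\langle\varnothing\rangle$ exist. Thus Theorem A gives the analogue for automorphism groups of the main theorem of [5], without its homomorphism extension hypothesis. It applies, for instance, to the universal homogeneous semilattice and distributive lattice.

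### Homogeneous oriented graphs

These structures are finite or $\omega$-categorical, and the finite case is trivial. We go through Cherlin's classification [3]; see also [2].

* The independent set, $\mathbb Q$, the generic tournament $T^\infty$, the random poset, the Henson digraphs, and the generic digraphs omitting an independent $n$-set are covered by (a)–(d).
* For the circular digraphs $S(2)$ and $S(3)$, a point stabilizer is the automorphism group of a generically coloured $\mathbb Q$. For the twisted poset $\mathcal P(3)$, it is that of the generically $3$-coloured poset. For the double covers $\widehat{\mathbb Q}$ and $\widehat{T^\infty}$, it is that of $\mathbb Q$ or $T^\infty$. Remark 5.2 applies in each case.
* For the generic $n$-partite tournament with $n$ finite, the subgroup preserving each part is open. Apply (b) and Remark 5.2.
* The generic $\omega$-partite tournament and the semigeneric tournament have ample generics [9]. For $\omega$-categorical structures this implies the three properties [12].

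There remain the lexicographic products, in either order, of an independent set and a homogeneous tournament. Each factor has an independence relation in which independent sets meet only inside the base. For a finite factor, take the whole structure as the only base. For $S(2)$, take the nonempty finite sets as bases, identify antipodal points of the circle, and require $B\setminus A$ to precede $C\setminus A$ in each arc cut out by $A$. This is relation (c) after naming any one point of $A$. The other factors are covered by (a)–(c).

Write the product as $M_1\times M_2$, with fibres copies of $M_2$. Call a finite set $A$ a base if its projection is a base of $M_1$ and each of its nonempty fibres is a base of $M_2$. Declare $B\perp_AC$ if independence holds for the projections, and in each fibre that meets $A$.

The automorphism group is the full wreath product, and no fibre disjoint from $A$ meets both $B$ and $C$. Each axiom therefore follows from the same axiom in the projection and in the fibres. Theorem A applies, and Corollary B is proved. ∎

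## References

1. G. M. Bergman, *Generating infinite symmetric groups*, Bull. London Math. Soc. 38 (2006).
2. T. Bernert, R. Sullivan, J. Winkel, S. Yang, *Determining the normal subgroups of the automorphism groups of ultrahomogeneous structures via stabilisers*, arXiv:2603.27890.
3. G. Cherlin, *The classification of countable homogeneous directed graphs and countable homogeneous $n$-tournaments*, Mem. Amer. Math. Soc. 131 (1998).
4. J. D. Dixon, P. M. Neumann, S. Thomas, *Subgroups of small index in infinite symmetric groups*, Bull. London Math. Soc. 18 (1986).
5. I. Dolinka, *The Bergman property for endomorphism monoids of some Fraïssé limits*, arXiv preprint, 2010.
6. M. Droste, W. C. Holland, *Generating automorphism groups of chains*, Forum Math. 17 (2005).
7. W. Hodges, *Model Theory*, Cambridge University Press, 1993 (background on Fraïssé limits).
8. W. Hodges, I. Hodkinson, D. Lascar, S. Shelah, *The small index property for $\omega$-stable $\omega$-categorical structures and for the random graph*, J. London Math. Soc. 48 (1993).
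9. J. Hubička, C. Jahel, M. Konečný, M. Sabok, *Extension property for partial automorphisms of the $n$-partite and semigeneric tournaments*, arXiv preprint, 2024.
10. J. Hyde, J. Jonušas, J. D. Mitchell, Y. Péresse, *Universal sequences for the order-automorphisms of the rationals*, arXiv:1401.7823.
11. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
12. A. S. Kechris, C. Rosendal, *Turbulence, amalgamation, and generic automorphisms of homogeneous structures*, Proc. London Math. Soc. 94 (2007).
13. A. Kwiatkowska, M. Malicki, *Ordered structures and large conjugacy classes*, arXiv:1903.00936.
14. A. Kwiatkowska, A. Panagiotopoulos, *The automorphism group of the random poset does not admit a generic pair*, arXiv:2012.04376 (cited only for its account of open problems).
15. Y. Li, *Automorphism groups of homogeneous structures with stationary weak independence relations*, arXiv preprint, 2019.
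16. M. Lupini, *Small index, automatic continuity, and strong boundedness for the random poset*, preprint, 2026, doi:10.5281/zenodo.23916046.
17. D. Macpherson, *A survey of homogeneous structures*, Discrete Math. 311 (2011).
18. I. Müller, *Fraïssé structures with universal automorphism groups*, J. Algebra 463 (2016).
19. C. Rosendal, S. Solecki, *Automatic continuity of homomorphisms and fixed points on metric compacta*, Israel J. Math. 162 (2007).
20. D. Siniora, S. Solecki, *Coherent extension of partial automorphisms, free amalgamation, and automorphism groups*, J. Symbolic Logic 85 (2020).
21. K. Tent, M. Ziegler, *On the isometry group of the Urysohn space*, J. London Math. Soc. 87 (2013).
22. J. K. Truss, *Infinite permutation groups II. Subgroups of small index*, J. Algebra 120 (1989).
23. G. Xue, J. Yang, *Stabilizer products and transitive subgroups of the random poset*, arXiv:2612.13409.
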